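\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\SU}{\operatorname{SU}}

\begin{document}
\title{The growth of topology of special Lagrangian 3-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{s1}

A {\it special Lagrangian $m$-fold}, or {\it SL $m$-fold}, is a real
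$m$-dimensional submanifold of a Calabi--Yau $m$-fold on which the
K\"ahler form $\omega$ and the imaginary part of the holomorphic volume
form $\Omega$ both vanish \cite{HaLa}. The definition also makes sense in
an {\it almost Calabi--Yau $m$-fold}, where $\omega$ need not be
Ricci-flat. The calibrated volume $\int_L\Re\Omega$ of a compact SL
$m$-fold $L$ depends only on its homology class, and $L$ moves in a smooth
moduli space of dimension $b^1(L)$ \cite{McLe}.

Joyce's theory of conical singularities \cite{Joy3,Joy5} was built in
order to compactify these moduli spaces, with a view to the SYZ conjecture
\cite{SYZ} and to counting invariants \cite{JoyC}. Its desingularization
theorems change the topology of an SL $m$-fold while keeping its homology
class. This raises a basic question about the size of the whole theory:
{\it how much topology can one homology class carry?}

For an embedded connected SL 2-fold, $b^1(L)=2+[L]\cdot[L]$, which is at
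most quadratic in the volume. The Betti numbers of complex submanifolds of
a projective manifold are bounded by a polynomial in the volume
\cite{Miln}. Mirror symmetry compares SL 3-folds in a class $Q\gamma$ with
bundles of rank proportional to $Q$, and so suggests moduli spaces of
dimension $O(Q^2)$. We show that SL 3-folds behave quite differently.

Call a compact connected SL 3-fold $X$ {\it admissible} if its
deformations can move each of its points in every direction, and it does
not fibre over the circle. (Definition \ref{d:adm} is the precise form.)
Admissible SL 3-folds exist in a flat torus and in Ricci-flat 3-folds with
holonomy $\SU(3)$, and they survive small changes of $\omega$ in its
K\"ahler class. Given one, we prove:
\begin{itemize}
\item[(a)] If $Q\geq14(k+1)$, the class $Q[X]$ contains a connected
embedded SL 3-fold with $b^1\geq 3^{2^k}$. So the dimension of the moduli
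space grows at least {\it doubly exponentially} with the volume (Theorem
\ref{t:A}).
\item[(b)] For a $C^\infty$-dense set of K\"ahler forms near $\omega$,
some {\it single} class $Q[X]$ contains connected embedded SL 3-folds with
arbitrarily large $b^1$. There are then infinitely many topological types
in one class, and moduli spaces of unbounded dimension (Theorem \ref{t:B}).
\item[(c)] Let $\varphi:\N\to\N$ be any function. For a {\it generic}
K\"ahler form near $\omega$, the class $Q[X]$ contains a connected embedded
SL 3-fold with $b^1\geq\varphi(Q)$ for infinitely many $Q$ (Theorem
\ref{t:C}).
\end{itemize}
Thus in the almost Calabi--Yau category there is no boundedness theorem,
and genericity does not restore any prescribed rate of growth. For a
Ricci-flat metric we do not decide whether $b^1$ is bounded in each class.
Part (a) shows how large such a bound would have to be.

The construction adds copies of $X$ one at a time. Suppose an SL 3-fold
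$N$ meets a copy of $X$ transversely, and we resolve some of the
intersection points with Lawlor necks of size $t$. To leading order the
necks act on the copy as point charges, and displace it by $t^3$ times
their electrostatic field. A further copy of $X$ then meets the result at
the {\it equilibria} of that field, and these are the places where the next
necks can go. Each step costs a fixed amount of volume, but $n$ charges can
have about $n^2$ equilibria.

Three things have to be dealt with.
\begin{itemize}
\item[(i)] We need the leading term of the displacement, which the
estimates in \cite{Joy3} do not give.
\item[(ii)] We may choose the size of each charge, but its position and its
sign are dictated by the previous step.
\item[(iii)] The equilibria must again be in a position from which the step
can be repeated.
\end{itemize}

Section \ref{s2} collects background, and \S\ref{s3} proves a gluing
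theorem that settles (i). Section \ref{s4} turns the geometric problem into
one about charges on $X$. In \S\ref{s5} we deal with (ii) and (iii) by
Descartes' rule of signs and prove (a). Section \ref{s6} proves (b) and
(c), and \S\ref{s7} gives examples.

We end with related work. Gluing of Lawlor necks \cite{Lawl} is due to
Butscher \cite{Buts}, Y.-I.\ Lee \cite{YLee}, D.\ Lee \cite{DLee} and Joyce
\cite{Joy3}. In particular the existence part of Theorem \ref{t:glue} is a
case of \cite[Th.~7.10]{Joy3}. Building Green's functions into an
approximate solution is familiar from Kapouleas' doubling constructions
\cite{Kapo}. The linear estimate in \S\ref{s33} is the truncation argument
for equations with $L^1$ data \cite{BoGa}. Counting equilibria of point
charges is Maxwell's problem \cite{GNS}, and we claim no novelty for the
quadratic count in itself.

He \cite{He} constructs SL submanifolds in multiples of a class as branched
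covers. For SL 3-folds {\it with boundary}, many singular points can be
produced through the boundary data \cite{JoyU,DiGa}, a freedom that is
absent here. Liu \cite{Liu} designs smooth metrics with wild
area-minimizing submanifolds. The passage from (b) to (c) follows
Kaloshin's argument for periodic points of diffeomorphisms \cite{Kalo}. We
know of no earlier superpolynomial lower bound for the topology of compact
SL submanifolds in terms of their volume.

\section{Special Lagrangian geometry}
\label{s2}

\subsection{Graphs, deformations and potentials}
\label{s21}

\begin{dfn}
An {\it almost Calabi--Yau $3$-fold} $(M,J,\omega,\Omega)$ is a compact
K\"ahler 3-fold, with metric $g$, together with a nowhere vanishing
holomorphic 3-form $\Omega$. There is a smooth function $\psi>0$ on $M$
such that $\Omega|_N=\psi^3e^{i\theta}\d V_g$ on each oriented Lagrangian
$N$, for some phase $e^{i\theta}$ on $N$. It is constant when $g$ is
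Ricci-flat. An immersed 3-fold $N$ is {\it special Lagrangian} if
$\omega|_N=\Im\Omega|_N=0$, and is then oriented by $\Re\Omega$. We call it
{\it nodal} if it is compact and its self-intersections, if any, are
transverse double points. The words `connected' and `component' refer to
the abstract manifold $N$.
\end{dfn}

We give each Lagrangian $N$ the metric $h=\psi^6g|_N$. The operators $*$,
$\d^*$ and $\Delta=\d^*\d$, and the word `harmonic', refer to $h$. The
reason for this choice is that $*_h=\psi^3*_g$ on 1-forms.

A {\it Lagrangian neighbourhood} of $N$ is a symplectic immersion $\Phi$ of
a neighbourhood of the zero section of $T^*N$ into $M$, extending the given
immersion. It takes the graph of a small closed 1-form $\alpha$ to a
Lagrangian, again called the graph of $\alpha$. Write $F(\alpha)\,\d V_h$
for the pull-back of $\Im\Omega$ to $N$ by this graph. By Cartan's formula,
as in \cite[\S5.3]{Joy3},
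\begin{equation}
\d F|_0(\alpha)\,\d V_h=\d\bigl(\cos\theta\,{*\alpha}
+w(\alpha)\cdot\Im\Omega|_N\bigr),
\label{e:lin}
\end{equation}
where $w(\alpha)$ is the tangential part of the vertical vector field
determined by $\alpha$. If $N$ is special Lagrangian this says
$\d F|_0(\alpha)=-\d^*\alpha$. The implicit function theorem then gives the
following; see \cite{McLe} and \cite[\S2]{Joy5}.

\begin{thm}
\label{t:mclean}
Let $X$ be a compact connected immersed SL $3$-fold, and $\cH$ its space of
harmonic $1$-forms.
\begin{itemize}
\item[\rm(i)] There is a smooth family of SL $3$-folds $X_\xi$, for small
$\xi\in\cH$, such that $X_\xi$ is the graph of a $1$-form
$\xi+O(|\xi|^2)$.
\item[\rm(ii)] If a K\"ahler form $\omega'$ is sufficiently
$C^\infty$-close to $\omega$ near $X$ and $\omega'|_X$ is exact, then there
is an SL $3$-fold for $(J,\omega',\Omega)$ that is $C^\infty$-close to $X$.
\end{itemize}
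\end{thm}

Let real {\it charges} $a_p$ be given at finitely many distinct points $p$
of a compact SL 3-fold, with sum zero on each component. Their
{\it potential} $G_a$ is the solution of $\Delta G_a=\sum a_p\delta_p$,
which is unique up to a constant on each component. Near $p$ it equals
$a_p/(4\pi d(p,\cdot))+O(1)$. Here and below, a bound $O(r^j)$ in terms of
a radius $r$ includes the bounds $O(r^{j-i})$ on $i$-th derivatives.

\subsection{Transverse intersections and Lawlor necks}
\label{s22}

Any two transverse SL planes in $\C^3$ can be moved by $\SU(3)$ to $\R^3$
and $\diag(e^{i\phi_1},e^{i\phi_2},e^{i\phi_3})\R^3$, with
$\phi_j\in(0,\pi)$. The sum $\sum\phi_j$ is $\pi$ or $2\pi$, and which it
is can be read off from the oriented intersection number of the planes.
Exchanging the planes replaces $\phi_j$ by $\pi-\phi_j$. So there is
exactly one way to name them $P^-,P^+$ such that
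\[
P^-=\R^3,\qquad P^+=\diag(e^{i\phi_1},e^{i\phi_2},e^{i\phi_3})\R^3,\qquad
\phi_1+\phi_2+\phi_3=\pi .
\]
Each double point $z$ of a nodal SL 3-fold thus has a {\it negative} and a
{\it positive} branch. We write $z^-,z^+$ for its two preimages.

If an SL plane is the graph over $\R^3$ of a small invertible symmetric
matrix $A$, then $\sum\phi_j/\pi$ is the number of negative eigenvalues of
$A$. So $\R^3$ is the positive branch exactly when $\det A>0$. Define the
{\it sign} of a nondegenerate zero of a closed 1-form $\alpha$ to be the
sign of $\det\nabla\alpha$. Since the intersection number of two graphs is
given by this determinant, we obtain:

\begin{lem}
\label{l:sign}
Suppose two SL $3$-folds are locally the graphs of $C^1$-small $1$-forms
$\alpha_1,\alpha_2$ over a third. They meet transversely at each
nondegenerate zero of $\alpha_1-\alpha_2$, and the graph of $\alpha_2$ is
the positive branch there exactly when the zero is positive.
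\end{lem}

For $b_1,b_2,b_3>0$ put $P(s)=s^{-2}\bigl(\prod_j(1+b_js^2)-1\bigr)$ and
\[
\vartheta_j(s)=\int_{-\infty}^s\frac{b_j\,\d x}{(1+b_jx^2)\sqrt{P(x)}},
\qquad z_j(s)=e^{i\vartheta_j(s)}\bigl(b_j^{-1}+s^2\bigr)^{1/2}.
\]
The {\it Lawlor neck} $\{(z_1(s)\sigma_1,z_2(s)\sigma_2,z_3(s)\sigma_3):
s\in\R,\ \sigma\in S^2\}$ is an embedded SL 3-fold. It is asymptotic to
$P^-\cup P^+$ with $\phi_j=\vartheta_j(\infty)$, and all triples of angles
with sum $\pi$ occur \cite{Lawl}, \cite[Th.~7.78]{Harv}. As $s\to-\infty$
we have $\vartheta_j(s)=c|s|^{-3}+O(|s|^{-5})$ with
$c=\frac13(b_1b_2b_3)^{-1/2}$, and $\phi_j-\vartheta_j(s)=\vartheta_j(-s)$.
Hence the two ends are the sets $\{x+i\nabla E^\pm(x):x\in P^\pm,\
|x|>T\}$, where
\begin{equation}
E^\pm=\pm c\,r^{-1}+O(r^{-2})\quad\text{as }r=|x|\to\infty.
\label{e:E}
\end{equation}
Dilating the neck gives any value $c>0$.

\section{Desingularization with control of the leading term}
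\label{s3}

\subsection{Statement of the result}

\begin{thm}
\label{t:glue}
Let $Y$ be a nodal SL $3$-fold in an almost Calabi--Yau $3$-fold, $D$ a set
of double points of $Y$, and $a_z>0$ for $z\in D$. Suppose that the charges
$\pm a_z$ at the points $z^\pm$ have sum zero on each component of $Y$, and
let $G$ be their potential. Suppose also that the manifold $N$ obtained
from $Y$ by joining $z^-$ to $z^+$ with a neck $S^2\times[0,1]$, for each
$z\in D$, is connected.

Then for all small $t>0$ there is a nodal SL $3$-fold $\tilde N^t$,
diffeomorphic to $N$ and homologous to $Y$, with the following properties.
\begin{itemize}
\item[\rm(i)] Its double points are small perturbations of those double
points of $Y$ that are not in $D$.
\item[\rm(ii)] Over each compact subset of $Y\setminus\{z^\pm:z\in D\}$,
the corresponding part of $\tilde N^t$ is the graph of a $1$-form
$t^3\d G+O(t^{7/2})$, with the error measured in $C^1$.
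\end{itemize}
\end{thm}

In the proof, $C$ denotes constants independent of $t$.

\subsection{The approximate solutions}
\label{s32}

For $z\in D$ choose a Darboux chart $\Upsilon_z$ centred at $z$ in which
the branches of $Y$ are the planes $P^\pm$, with unitary derivative at $0$
and $\Upsilon_z^*\Omega=\psi(z)^3\,\d z_1\wedge\d z_2\wedge\d z_3$ at $0$.
Choose a Lagrangian neighbourhood of $Y$ that near $z^\pm$ is
$(x,y)\mapsto\Upsilon_z(x+iy)$, for $x,y\in P^\pm$. Let $L_z$ be the Lawlor
neck with $c=a_z/(4\pi\psi(z)^3)$. In these coordinates
\begin{equation}
G=\pm c\,r^{-1}+O(1)\quad\text{near }z^\pm.
\label{e:G}
\end{equation}

Let $\chi$ be a cut-off function equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. On the complement in $Y$ of the balls $r\leq Tt$ about the
points $z^\pm$, put
\[
u=t^3G+\chi(r/\sqrt t)\bigl(t^2E^\pm(x/t)-t^3G\bigr),
\]
the second term being present only near the $z^\pm$. Where $r\leq\sqrt t$
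the graph of $\d u$ lies in $\Upsilon_z(tL_z)$. Adding the compact cores of
the $\Upsilon_z(tL_z)$ therefore gives a closed Lagrangian $N^t$,
diffeomorphic to $N$ and homologous to $Y$.

Let $\rho:N^t\to(0,\infty)$ be a smooth function that equals $r$ on the
branches near each $z^\pm$, is comparable to $t$ on the cores, and is
comparable to $1$ elsewhere. Give $N^t$ a Lagrangian neighbourhood as in
\cite[\S6.3]{Joy3}. Over the graph of $\d u$ we use the neighbourhood of
$Y$, translated by $\d u$. Over the cores we use the dilation of a
neighbourhood of $L_z$ that equals $(x,y)\mapsto x+i(\nabla E^\pm+y)$ on
its ends. The two agree where they overlap.

There is $c_0>0$ such that this neighbourhood contains all covectors of
length at most $c_0\rho$, and the following holds. Write $B_p$ for the ball
of radius $c_0\rho(p)$ about $p\in N^t$. After rescaling by $\rho(p)^{-1}$,
the doubled ball $2B_p$, its metric, the neighbourhood over it and the
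pull-back of $\Omega$ lie in a $C^\infty$-precompact family independent of
$p$ and $t$. Indeed, they are uniformly modelled on pieces of $Y$, of
$L_z$, or of $P^\pm$.

For a tensor $S$ on $N^t$ put
\[
|S|_k(p)=\sum_{j=0}^k\rho(p)^j\sup_{B_p}|\nabla^jS|
+\rho(p)^{k+1/2}[\nabla^kS]_{1/2,B_p},
\]
where the last term is a H\"older seminorm. For 1-forms $\alpha$ and
functions $v$ we use the norms
\[
\|\alpha\|=\sup\rho^2|\alpha|_1,\qquad
\|v\|_*=\int_{N^t}|v|\,\d V_h+\sup\rho^3|v|_0 .
\]
Let $F$ be the function of \S\ref{s21} for $N^t$, and put $e=F(0)$.

\begin{lem}
\label{l:err}
We have $|e|_1\leq Cb$, where $b=t^3\rho^{-2}$ when $\rho\leq3\sqrt t$ and
$b=t^6\rho^{-6}$ otherwise. Hence $\|e\|_*\leq Ct^{7/2}$.
\end{lem}

\begin{proof}
In the chart, $\Im\Omega$ differs from its value at $0$ by a smooth form
that vanishes at $0$ and restricts to zero on $P^\pm$. The constant part
vanishes on $tL_z$. So $e=O(t)$ on the cores, and
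$e=O(|\d u|+r|\nabla^2u|)=O(t^3r^{-2})$ for $Tt\leq r\leq\sqrt t$.

For $r\geq\sqrt t$ we expand about the SL 3-fold $Y$. Up to a uniformly
controlled ratio of volume forms, $e=-\Delta u+O(t^6\rho^{-6})$. Here
$\Delta u=0$ for $r\geq2\sqrt t$. For $\sqrt t\leq r\leq2\sqrt t$,
equations \eqref{e:E} and \eqref{e:G} give
$u-t^3G=O(t^4r^{-2}+t^3)=O(t^3)$, so $\Delta u=O(t^3r^{-2})$. This proves
the first claim. The second follows by integration.
\end{proof}

\subsection{A linear estimate}
\label{s33}

If $Y$ is disconnected then $\Delta$ has small eigenvalues on $N^t$. They
do not affect the following estimate for $\d f$.

\begin{lem}
\label{l:linear}
If $\Delta f=v$ on $N^t$, then $\|\d f\|\leq C\|v\|_*$.
\end{lem}

\begin{proof}
Put $m=\int|v|$. Fix $p$, write $B=2B_p$ and $\rho=\rho(p)$, and subtract
from $f$ its median on $B$. For $s>0$ let $f_s=\max(-s,\min(s,f))$. Then
\[
\int_{N^t}|\d f_s|^2=\int_{N^t}vf_s\leq sm .
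\]
As $f_s$ has median $0$ on $B$, the scale-invariant Sobolev--Poincar\'e
inequality gives $\|f_s\|_{L^6(B)}\leq C(sm)^{1/2}$. So the part of $B$
where $|f|\geq s$ has volume at most $C\min(\rho^3,m^3s^{-3})$. Integrating
over $s$ yields $\int_B|f|\leq C\rho^2m$. The interior Schauder estimate on
$B$ now gives
\[
\rho\,|\d f|_1(p)\leq C\Bigl(\rho^{-3}\int_B|f|
+\rho^2\sup_B|v|_0\Bigr)\leq C\rho^{-1}\|v\|_* .\qedhere
\]
\end{proof}

\subsection{The proof of Theorem \ref{t:glue}}

Write $F(\alpha)=e-\d^*\alpha+R(\alpha)$. By \eqref{e:lin} and Lemma
\ref{l:err}, the linear part of $R$ has coefficients of size $O(b)$ after
rescaling. The remainder is quadratic in $(\rho^{-1}\alpha,\nabla\alpha)$,
with uniform bounds by \S\ref{s32}. So if $t^{-3}\|\alpha\|$ and
$t^{-3}\|\alpha'\|$ are small, then
\[
|R(\alpha)-R(\alpha')|_0\leq C\bigl(b+\rho^{-3}(\|\alpha\|+\|\alpha'\|)
\bigr)\rho^{-3}\|\alpha-\alpha'\| .
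\]
We have $\sup b+\int b\rho^{-3}\leq Ct$ and
$\sup\rho^{-3}+\int\rho^{-6}\leq Ct^{-3}$. Therefore
\begin{equation}
\|R(\alpha)-R(\alpha')\|_*\leq C\bigl(t+t^{-3}(\|\alpha\|+\|\alpha'\|)
\bigr)\|\alpha-\alpha'\| .
\label{e:R}
\end{equation}

Every graph over $N^t$ is homologous to $Y$, so $F(\alpha)$ has integral
zero, and hence so does $e+R(\alpha)$. As $N^t$ is connected we can define
a map on exact 1-forms by $\alpha\mapsto\d f$, where
$\Delta f=e+R(\alpha)$. By Lemmas \ref{l:err} and \ref{l:linear} and
\eqref{e:R}, for a large constant $C'$ and small $t$ it is a contraction of
the ball $\|\alpha\|\leq C't^{7/2}$. The fixed point $\alpha=\d f$
satisfies $F(\d f)=0$, and is smooth by elliptic regularity. Let
$\tilde N^t$ be its graph.

Part (ii) follows from $\|\alpha\|\leq C't^{7/2}$. Also
$\rho^{-1}|\alpha|_1\leq Ct^{1/2}$ everywhere, so $\tilde N^t$ is
$C^1$-close to $N^t$ at the scale $\rho$. Hence it is embedded near each
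$z\in D$, where no other sheet of $Y$ passes. Elsewhere it is $C^1$-close
to $Y$, which gives (i).\hfill$\square$

\section{Stacking copies of an SL 3-fold}
\label{s4}

\subsection{Setting up the problem}

\begin{dfn}
\label{d:adm}
Let $\iota:X\to M$ be a connected nodal SL 3-fold, with space of harmonic
1-forms $\cH$. We call $X$ {\it free} if for each $z\in\iota(X)$ the
evaluation map $\cH\to\bigoplus_{x\in\iota^{-1}(z)}T_x^*X$ is surjective.
We call $X$ {\it admissible} if it is free and the manifold $X$ does not
fibre over the circle.
\end{dfn}

Harmonic forms depend continuously on the metric, so admissibility is
preserved by the deformations in Theorem \ref{t:mclean}. Throughout
\S\S\ref{s4}--\ref{s6} we fix an admissible $X$.

\begin{lem}
\label{l:generic}
Let $N$ be a nodal SL $3$-fold. For almost every small $\xi\in\cH$, the
union $N\sqcup X_\xi$ is nodal.
\end{lem}

\begin{proof}
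By freeness the evaluation map of the family $X_\xi$ is a submersion to
$M$, and each double point of $X_\xi$, as a function of $\xi$, is also a
submersion to $M$. By Sard's theorem, for almost every $\xi$ the 3-fold
$X_\xi$ is transverse to $N$ and misses the double points of $N$, and its
own double points miss $N$.
\end{proof}

Give a transverse intersection of $N$ with $X_\xi$ the sign $+$ if $X_\xi$
is its positive branch, and the sign $-$ otherwise. This is the sign of the
charge that a neck there would place on $X_\xi$.

\begin{dfn}
A {\it configuration} is a finite list of points, each with a sign.
Repetitions are allowed, and $\cup$ denotes concatenation. A configuration
$S$ in $X$ is {\it $Q$-attainable} if for every $\epsilon>0$ there are
\begin{itemize}
\item a connected nodal SL 3-fold $N$ in the class $Q[X]$,
\item an element $\xi\in\cH$ with $|\xi|<\epsilon$, and
\item distinct transverse intersections of $N$ with $X_\xi$, one for each
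entry of $S$, having the sign of that entry and lying within $\epsilon$ of
it in $X_\xi\cong X$.
\end{itemize}
\end{dfn}

A sublist of a $Q$-attainable configuration is $Q$-attainable, and so is a
limit of $Q$-attainable configurations. By Lemma \ref{l:generic} we may
always suppose that $N\sqcup X_\xi$ is nodal.

\subsection{Adding a sheet}

The next proposition is the only step in which volume is added.

\begin{prop}
\label{p:move}
Suppose $S\cup S'$ is $Q$-attainable, where $S$ is a nonempty list of
distinct points. Let $a_p$, for $p\in S$, be nonzero charges with the signs
of $S$ and sum zero. Let $\eta\in\cH$, and let $S''$ be any finite set of
nondegenerate zeros of $\d G_a+\eta$ in $X\setminus S$, with their signs.
Then $S'\cup S''$ is $(Q+1)$-attainable.
\end{prop}

\begin{proof}
Take $N$ and $\xi$ for $S\cup S'$, with a small tolerance $\epsilon$ and
with $Y=N\sqcup X_\xi$ nodal. Apply Theorem \ref{t:glue} to the double
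points belonging to $S$, with weights $|a_p|$. The charges on $X_\xi$ are
the $a_p$, and those on $N$ are the $-a_p$, so both sums vanish. We obtain
connected nodal SL 3-folds $\tilde N^t$ in the class $(Q+1)[X]$. Away from
the necks, one part of $\tilde N^t$ is the graph of $t^3\d G+o(t^3)$ over
$X_\xi$. As $\epsilon\to0$, the form $\d G|_{X_\xi}$ tends to $\d G_a$
smoothly away from $S$.

Now put $\xi'=\xi-t^3\eta$. Then $X_{\xi'}$ is the graph over $X_\xi$ of
$-t^3\eta_\xi+o(t^3)$, where $\eta_\xi\to\eta$ as $\xi\to0$. The difference
of the two 1-forms is $t^3(\d G+\eta_\xi)+o(t^3)$ in $C^1$. Choose first
$\epsilon$ and then $t$ small. By Lemma \ref{l:sign}, this part of
$\tilde N^t$ meets $X_{\xi'}$ transversely near each point of $S''$, with
the required sign. The intersections belonging to $S'$ are transverse and
lie away from the necks, so they persist on the part of $\tilde N^t$ coming
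from $N$.
\end{proof}

\subsection{A supply of charges}

By freeness and Sard's theorem, some $\eta_0\in\cH$ has only nondegenerate
zeros. It has at least one, since a closed 3-manifold with a nowhere
vanishing closed 1-form fibres over the circle \cite{Tisc}. As $\chi(X)=0$,
it has zeros $p_+,p_-$ of both signs. Call the configuration
$R_0=\{p_+,p_-\}$ the {\it reserve}. It is 1-attainable: take $N=X$ and
$\xi=-s\eta_0$ for small $s>0$.

Let $U\subset X$ be the set of points that are a nondegenerate zero of some
element of $\cH$. It is nonempty, and open by freeness. Since $\eta$ and
$-\eta$ have zeros of opposite signs, each point of $U$ occurs with both
signs.

\begin{prop}
\label{p:add}
If $R_0\cup S$ is $Q$-attainable, and $p$ is any point of $U$ with either
sign, then $R_0\cup S\cup\{p\}$ is $(Q+1)$-attainable.
\end{prop}

\begin{proof}
Choose $\eta\in\cH$ with a nondegenerate zero of the given sign at $p$.
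Since we may take limits, and $X$ is free, we may assume that
$\eta(p_\pm)\ne0$. Put charges $\pm s$ at $p_\pm$, and consider
$\d G_a+\eta$ as $s\to0$. It has a nondegenerate zero of the given sign
tending to $p$.

Rescale normal coordinates at $p_\pm$ by $s^{-1/2}$. The coefficients of
the form then converge to those of $\eta(p_\pm)\pm\d(1/4\pi|x|)$. This
limit has one zero. The Hessian of $1/|x|$ has eigenvalues
$|x|^{-3}(2,-1,-1)$, so the zero is nondegenerate, with sign $\pm$. Thus
$\d G_a+\eta$ also has zeros converging to the reserve, with its signs.
Apply Proposition \ref{p:move}, using the charges on $R_0$, and let
$s\to0$.
\end{proof}

\begin{prop}
\label{p:close}
If $R_0\cup S$ is $Q$-attainable and $S$ has $n$ entries, then for each
$Q'>Q$ the class $Q'[X]$ contains a connected embedded SL $3$-fold $L$ with
$b^1(L)\geq n+1$.
\end{prop}

\begin{proof}
By Proposition \ref{p:add} we may assume $Q'=Q+1$. Take $Y=N\sqcup X_\xi$
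nodal. Its two components meet in at least $n+2$ points, among which both
signs occur. So we can give positive weights to {\it all} the double points
of $Y$ in such a way that the charges sum to zero on each component. (A
self-intersection of one component contributes nothing to the sums.) By
Theorem \ref{t:glue} the result $L$ is embedded. Joining two connected
manifolds by at least $n+2$ necks gives $b^1(L)\geq n+1$.
\end{proof}

\section{Doubly exponential growth}
\label{s5}

\subsection{Passing to point charges in $\R^3$}

Fix $o\in U$ and an isometry $\R^3\cong T_oX$.

\begin{dfn}
A configuration $\Sigma$ in $\R^3$ {\it has cost $Q$} if, for each
$\epsilon>0$ and all sufficiently small $\ell>0$, there is a configuration
$\Sigma_\ell$ within $\epsilon$ of $\Sigma$, with the same signs, such that
$R_0\cup\exp_o(\ell\Sigma_\ell)$ is $Q$-attainable.
\end{dfn}

This property passes to sublists and to limits. The empty configuration has
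cost $1$. The sign of a nondegenerate critical point of a function $u$ will
mean the sign of that zero of $\d u$.

\begin{lem}
\label{l:rules}
\begin{itemize}
\item[\rm(i)] If $\Sigma$ has cost $Q$, then $\Sigma$ together with any one
signed point has cost $Q+1$.
\item[\rm(ii)] Suppose $\Sigma\cup\Sigma'$ has cost $Q$, where $\Sigma$ is
a nonempty list of distinct points. Let $u=\sum_{p\in\Sigma}a_p/|x-p|$,
where each $a_p$ is nonzero with the sign of $p$. If $\Sigma''$ is a finite
set of nondegenerate critical points of $u$, then $\Sigma'\cup\Sigma''$ has
cost $Q+2$.
\end{itemize}
\end{lem}

\begin{proof}
Part (i) is Proposition \ref{p:add}. For (ii), use Proposition \ref{p:add}
to add a fixed point $p_*\in U\setminus\{o\}$, and let it carry the charge
$-\sum a_p$. If this is zero, discard it. Put the charges $a_p$ at the
points of $\exp_o(\ell\Sigma_\ell)$ corresponding to $\Sigma$. As
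$\epsilon,\ell\to0$, the function $4\pi\ell\,G_a(\exp_o\ell x)$ converges
to $u$, up to constants, smoothly on compact subsets of
$\R^3\setminus\Sigma$. Nondegenerate critical points persist, so
Proposition \ref{p:move} with $\eta=0$ applies.
\end{proof}

\subsection{Two constructions with point charges}

Both constructions rest on the following form of Descartes' rule of signs.

\begin{lem}
\label{l:desc}
Let $0<\rho_1<\dots<\rho_n$ and $0<s_1<\dots<s_{n-1}$. There are nonzero
$a_1,\dots,a_n$ with alternating signs such that
\[
\phi(s)=\sum_{i=1}^na_i(s^2+\rho_i^2)^{-1/2}
\]
has $\phi'(s_j)=0$ for all $j$, and the numbers $\phi''(s_j)$ are nonzero
with alternating signs. The sign of $a_1$ may be prescribed.
\end{lem}

\begin{proof}
We claim that for $\gamma>0$ and $a\ne0$, the function
$\sum a_i(\sigma+\rho_i^2)^{-\gamma}$ has at most as many zeros in
$\sigma>0$, counted with multiplicity, as the sequence $(a_i)$ has changes
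of sign. This is clear if there are none. Otherwise choose $b$ strictly
between two values $\rho_i^2$ at which a change occurs. Multiply by
$(\sigma+b)^\gamma$ and differentiate, to get
\[
\gamma(\sigma+b)^{\gamma-1}\sum_i a_i(\rho_i^2-b)
(\sigma+\rho_i^2)^{-\gamma-1}.
\]
The new coefficients have one change of sign fewer, and the claim follows
from Rolle's theorem by induction.

The $n-1$ linear equations $\phi'(s_j)=0$ have a solution $a\ne0$. Apply
the claim to $-\phi'(s)/s$, with $\sigma=s^2$ and $\gamma=3/2$. It shows
that $(a_i)$ changes sign $n-1$ times, and that the $s_j$ are simple zeros
of $\phi'$ and its only positive zeros. Finally, we may replace $a$ by
$-a$.
\end{proof}

Let $\Pi$ be the plane $x_3=0$. We call a configuration in $\Pi$
{\it alternating about $q\in\Pi$} if the distances of its points from $q$
are positive and distinct, and the signs alternate in order of distance.
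An {\it axial configuration of length $n$ over $q$} consists of points
$q\pm s_je_3$, with $0<s_1<\dots<s_n$, where the sign depends only on $j$
and alternates with $j$.

The first construction moves charges from the plane onto an axis.

\begin{prop}
\label{p:axis}
Suppose $A\cup\Sigma'$ has cost $Q$, where $A$ consists of $n$ points
alternating about $q$. Then $A'\cup\Sigma'$ has cost $Q+6$ for some axial
configuration $A'$ of length $n-1$ over $q$.
\end{prop}

\begin{proof}
Choose $0<s_1<\dots<s_{n-1}$, and apply Lemma \ref{l:desc} to the distances
$\rho_i$ of the points of $A$ from $q$. This gives charges with the signs
of $A$, whose potential $u$ restricts to $\phi(s)$ on the axis $q+se_3$.

At a cost of $4$, add positive points at $q\pm\lambda e_1$ and negative
points at $q\pm\lambda e_2$, with $\lambda>0$ chosen so as to avoid $A$.
Let $w$ be the potential of unit charges at these four points. By symmetry
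$\d w=0$ along the axis. Its Hessian there is $\diag(\mu,-\mu,0)$, with
$\mu=6\lambda^2(\lambda^2+s^2)^{-5/2}>0$.

So for small $\epsilon>0$, the function $w+\epsilon u$ has nondegenerate
critical points converging to the points $q\pm s_je_3$. The determinant of
its Hessian at them is $-\epsilon\mu^2\phi''(s_j)+O(\epsilon^2)$, and the
signs therefore alternate with $j$. Apply Lemma \ref{l:rules}(ii) and let
$\epsilon\to0$.
\end{proof}

The second construction returns to the plane, and squares the number of
points.

\begin{prop}
\label{p:square}
Let $n\geq2$ be even. Suppose $A_1\cup A_2$ has cost $Q$, where $A_1,A_2$
are axial configurations of length $n+1$ over distinct points $q_1,q_2$.
Then there is a configuration $A_1'\cup A_2'$ of cost $Q+2$, where
$A_1',A_2'$ each consist of $n^2$ points of $\Pi$, alternating about
distinct points $q_1',q_2'$.
\end{prop}

\begin{proof}
Put $d=|q_1-q_2|$ and choose $d<r_1<\dots<r_n<2d$. For $k=1,2$ apply Lemma
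\ref{l:desc}, taking the heights of the points of $A_k$ as the $\rho_i$ and
the $r_j$ as the prescribed critical points. Give the two points at height
$\pm\rho_i$ the same charge $a_i$. The resulting potential $u_k$ is
symmetric about the axis over $q_k$, is even in $x_3$, and equals
$2\phi_k(|x-q_k|)$ on $\Pi$.

Hence $\d u_k=0$ on each circle $C_{k,j}=\{x\in\Pi:|x-q_k|=r_j\}$. As $u_k$
is harmonic, its Hessian on $C_{k,j}$ is
\[
\lambda_{k,j}(\nu_k\otimes\nu_k-e_3\otimes e_3),
\]
where $\nu_k$ is the unit normal to the circle in $\Pi$, and
$\lambda_{k,j}=2\phi_k''(r_j)$ alternates in sign with $j$.

Since $|r_i-r_j|<d<r_i+r_j$, the circles $C_{1,i}$ and $C_{2,j}$ cross
transversely at two points, one on each side of the line $q_1q_2$. Both are
critical points of $u_1+\epsilon u_2$. If $\beta$ is the angle of crossing,
the Hessian there has determinant
\[
-\epsilon\,\lambda_{1,i}\,\lambda_{2,j}\,
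(\lambda_{1,i}+\epsilon\lambda_{2,j})\sin^2\beta .
\]
For small $\epsilon>0$ this is nonzero and has the sign of
$-\lambda_{2,j}$. Let $A_1',A_2'$ be the sets of crossing points on the two
sides of the line. By Lemma \ref{l:rules}(ii), $A_1'\cup A_2'$ has cost
$Q+2$.

Finally, let $q'=(1-\tau)q_1+\tau q_2$. A point $x$ of
$C_{1,i}\cap C_{2,j}$ satisfies
\[
|x-q'|^2=(1-\tau)r_i^2+\tau r_j^2-\tau(1-\tau)d^2 .
\]
For small $\tau>0$ these distances are ordered lexicographically in
$(i,j)$. The sign depends only on the parity of $j$, and $n$ is even, so
both $A_1'$ and $A_2'$ are alternating about $q'$. Two different small
values of $\tau$ give $q_1'$ and $q_2'$.
\end{proof}

\subsection{The first main result}

\begin{thm}
\label{t:A}
Let $X$ be an admissible SL $3$-fold in an almost Calabi--Yau $3$-fold $M$.
If $k\geq0$ and $Q\geq14(k+1)$, then the class $Q[X]\in H_3(M,\Z)$ contains
a compact, connected, embedded SL $3$-fold $L$ with
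\[
b^1(L)\geq3^{2^k}.
\]
\end{thm}

\begin{proof}
By Lemma \ref{l:rules}(i), there is a configuration of cost $13$ made up of
two sets of $n_0=6$ points, alternating about distinct points of $\Pi$.
Suppose we have such a pair of sets, with $n_k$ points each and $n_k$ even.
Two applications of Proposition \ref{p:axis} give two axial configurations
of length $n_k-1$. Proposition \ref{p:square} then gives a new pair with
$n_{k+1}=(n_k-2)^2$ points each. The cost has gone up by $6+6+2=14$.

By induction $n_k-2=(2+\sqrt3)^{2^k}+(2-\sqrt3)^{2^k}\geq3^{2^k}$. So the
reserve together with some list of $2n_k$ points of $X$ is
$(13+14k)$-attainable. Now apply Proposition \ref{p:close}.
\end{proof}

When $M$ is Ricci-flat, $\vol(L)=Q\vol(X)$. Thus
$b^1(L)\geq\exp\exp(c\vol(L))$ for some $c>0$ and all large $Q$. Products
with flat tori give the same growth in every dimension $m>3$.

If the last gluing is omitted, we obtain nodal SL 3-folds in the class
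$Q[X]$ with at least $3^{2^k}$ singular points. So the number of isolated
conical singularities is not polynomially bounded by the volume either.

\section{Unbounded topology in a single class}
\label{s6}

We now allow $\omega$ to vary. With a number of charges depending only on
$K$ we shall make a critical point that is degenerate to order $K$. A
change of metric, small in $C^{K-3}$, then breaks it into infinitely many
nondegenerate ones.

\subsection{Very degenerate critical points}

Choose $o\in U$ that is not a preimage of a double point of $X$.

\begin{lem}
\label{l:jets}
For each $K\geq3$ there are finitely many charges at points of
$U\setminus\{o\}$, with sum zero, and coordinates centred at $o$ in which
\[
G_a=\mathrm{const}+x_1x_2+f(x_3),\qquad f(x_3)=O(x_3^K).
\]
\end{lem}

\begin{proof}
We first find a local harmonic function $u$ of this form. In normal
coordinates at $o$, every homogeneous harmonic polynomial is the leading
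term of a local harmonic function \cite{Bers}. Start from one with leading
term $x_1x_2$. The Morse lemma with parameter $x_3$ puts it in the form
$x_1x_2+f(x_3)$, where $f(x_3)$ is its critical value on the slice of
height $x_3$.

Suppose $f=cx_3^j+O(x_3^{j+1})$ with $j\geq3$. There is a harmonic
polynomial of degree $j$ equal to $cx_3^j$ on the $x_3$-axis. Subtracting a
harmonic function with this leading term makes $f=O(x_3^{j+1})$. So we can
achieve $f=O(x_3^K)$, and this property depends only on the $K$-jet of $u$.

It remains to show that the potentials $G_a$ realize all $K$-jets at $o$ of
local harmonic functions, up to constants. They form a vector space. Let
$\lambda$ be a distribution supported at $o$ that annihilates the constants
and all the $G_a$, and solve $\Delta v=\lambda$ on $X$. Taking charges
$\pm1$ at two points shows that $v$ is constant on $U\setminus\{o\}$. By
unique continuation \cite{Aron} it is constant on $X\setminus\{o\}$, so we
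may assume it is supported at $o$. Then $\lambda(u)=v(\Delta u)=0$ for
every local harmonic function $u$, as required.
\end{proof}

\subsection{Changing the metric}

\begin{lem}
\label{l:metric}
Let $u=x_1x_2+f(x_3)$ be harmonic for a metric $h$ near $0\in\R^3$, with
$f=O(x_3^K)$ and $K\geq k+3$. Then there are a smooth metric $h'$,
arbitrarily $C^k$-close to $h$, and an $h'$-harmonic function $u'$ with
infinitely many nondegenerate critical points, such that $(h',u')=(h,u)$
outside an arbitrarily small neighbourhood of $0$.
\end{lem}

\begin{proof}
Harmonicity means $\dv(A\nabla u)=0$, where $A=\sqrt{\det h}\,h^{-1}$ and
$\dv,\nabla$ are Euclidean. In dimension three $h=(\det A)A^{-1}$, so it is
enough to change the symmetric matrix $A$.

Replace $u$ by $\ell^{-2}u(\ell x)$ and $A$ by $A(\ell x)$, for small
$\ell>0$. Put $r^2=x_1^2+x_2^2$, and work on the cylinder $r\leq3$,
$|x_3|\leq3$. Call a quantity {\it small} if it is $O(\ell^{K-2})$ in every
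$C^j$ norm. The rescaled $f$ is small.

Fix a smooth function $f_0$ with infinitely many nondegenerate critical
points in $(-1,1)$, for instance a primitive of $e^{-1/s^2}\sin(1/s)$.
Choose a small function $\tilde f$ equal to $\ell^{K-2}f_0$ on $[-1,1]$ and
to $f$ outside $[-2,2]$. With $\chi$ as in \S\ref{s32}, put
\[
u'=u+\chi(r)(\tilde f-f)(x_3).
\]
For $r\leq1$ we have $u'=x_1x_2+\tilde f(x_3)$, which has infinitely many
nondegenerate critical points. The error $e=\dv(A\nabla u')$ is small, is
supported in $\{r\leq2,|x_3|\leq2\}$, and has integral zero.

First we remove the error near the axis. Put
\[
w=-\chi(2r)\int_0^1s\,e(sx_1,sx_2,x_3)\,\d s,\qquad
B_1=w\,(e_1\otimes e_2+e_2\otimes e_1).
\]
Then $B_1$ is small and compactly supported, and
$B_1\nabla u'=w\,(x_1,x_2,0)$. The divergence of this vector field is
$2w+r\partial_rw$, which equals $-e$ for $r\leq\frac12$. So
$\dv((A+B_1)\nabla u')$ is small, has integral zero, and is supported in
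$\{\frac12\leq r\leq2,\ |x_3|\leq2\}$.

The open set $V=\{\frac14<r<3,\ |x_3|<3\}$ is connected. By the Poincar\'e
lemma with compact supports, the remaining error equals $-\dv W$ for a
small vector field $W$ compactly supported in $V$. On $V$ the vector
$n=\nabla u'$ is bounded away from zero. So
\[
B_2=|n|^{-2}(W\otimes n+n\otimes W)-|n|^{-4}(W\cdot n)\,n\otimes n
\]
is small and symmetric, and $B_2\nabla u'=W$. Hence
$\dv((A+B_1+B_2)\nabla u')=0$. In the original coordinates, $B_1+B_2$ is
supported within $O(\ell)$ of $0$ and has $C^k$ norm $O(\ell^{K-2-k})$,
which tends to zero with $\ell$.
\end{proof}

\begin{lem}
\label{l:kahler}
Let $h'$ be a metric on $X$ that is $C^{k+2}$-close to $h$ and equals $h$
outside a small neighbourhood of $o$. Then there is a K\"ahler form
$\omega'$ in the class $[\omega]$, $C^k$-close to $\omega$, for which $X$
is special Lagrangian with metric $h'$.
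\end{lem}

\begin{proof}
On an SL 3-fold, $h=(\Re\Omega/\d V_g)^2g$. This relation is homogeneous of
degree $-2$ in $g$, and determines $g|_X$ smoothly from $h$. Let $g'$
correspond to $h'$, and put $b=g'-g|_X$.

Near $o$ define $\varphi(\exp Jv)=\frac12b(v,v)$ for $v\in TX$, and
multiply by a fixed cut-off in $|v|$. Normalize $\d^c$ so that
$\d\d^c(\frac12y^2)=\d x\wedge\d y$ on $\C$. As $\varphi$ and $\d\varphi$
vanish along $X$, we have $\d\d^c\varphi(v,v')=0$ and
$\d\d^c\varphi(v,Jv')=b(v,v')$ for $v,v'\in TX$. So
$\omega'=\omega+\d\d^c\varphi$ has the required properties.
\end{proof}

\subsection{The second and third main results}

\begin{thm}
\label{t:B}
Let $X$ be an admissible SL $3$-fold in $(M,J,\omega,\Omega)$, and let
$k\geq0$. There is $Q_0$ with the following property. Arbitrarily
$C^k$-close to $\omega$ there is a smooth K\"ahler form
$\omega'\in[\omega]$ such that, in $(M,J,\omega',\Omega)$, each class
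$Q[X]$ with $Q\geq Q_0$ contains compact, connected, embedded SL $3$-folds
with arbitrarily large first Betti number.
\end{thm}

\begin{proof}
Apply Lemma \ref{l:jets} with $K=k+5$. Let $S$ be the set of points
carrying nonzero charges, with the signs of those charges, and put
$Q_0=|S|+3$. Lemma \ref{l:metric} gives a metric $h'$, as $C^{k+2}$-close
to $h$ as we like, and a modification $u'$ of $G_a$ near $o$. The function
$u'$ is the potential of the same charges for $h'$, and it has infinitely
many nondegenerate critical points. Let $\omega'$ be given by Lemma
\ref{l:kahler}.

Harmonic forms for $h'$ are $C^1$-close to those for $h$. So $X$ is
admissible for $\omega'$. By freeness, each point of $S$ is still a
nondegenerate zero of some harmonic form. Thus \S\ref{s4} applies to
$\omega'$, with its own reserve $R_0$.

By Proposition \ref{p:add}, $R_0\cup S$ is $(|S|+1)$-attainable. By
Proposition \ref{p:move}, $R_0\cup S''$ is $(|S|+2)$-attainable for
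{\it every} finite set $S''$ of nondegenerate critical points of $u'$.
Proposition \ref{p:close} finishes the proof.
\end{proof}

By Theorem \ref{t:mclean}(ii), there is a $C^\infty$-open neighbourhood
$\mathcal U$ of $\omega$, among K\"ahler forms in its class, for which $X$
deforms to an admissible SL 3-fold. Theorem \ref{t:B} applies at every
point of $\mathcal U$ and for every $k$. So the forms for which a single
class contains infinitely many topological types are $C^\infty$-dense in
$\mathcal U$.

\begin{thm}
\label{t:C}
Let $\varphi:\N\to\N$ be any function. For all K\"ahler forms in a residual
subset of $\mathcal U$, there are infinitely many $Q$ such that $Q[X]$
contains a compact, connected, embedded SL $3$-fold with
$b^1\geq\varphi(Q)$.
\end{thm}

\begin{proof}
Let $\mathcal U_j$ be the set of forms in $\mathcal U$ for which such an SL
3-fold exists for some $Q\geq j$. It is open by Theorem
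\ref{t:mclean}(ii), and dense by Theorem \ref{t:B}. Take
$\bigcap_j\mathcal U_j$.
\end{proof}

\section{Examples}
\label{s7}

It remains to show that admissible SL 3-folds exist. Let
$\gamma=e^{2\pi i/3}$, and let $T=\C^3/(\Z+\gamma\Z)^3$ with its flat
Calabi--Yau structure. Multiplication by $\gamma$ preserves this structure
and has 27 fixed points. Blowing up their images in $T/\Z_3$ gives a simply
connected Calabi--Yau 3-fold $Z$, whose Ricci-flat K\"ahler metrics have
holonomy $\SU(3)$ \cite[Ch.~6]{JoyB}.

Let $\omega_s$ be the Ricci-flat K\"ahler form on $Z$ whose class is the
pull-back of the flat class minus $s$ times the sum of the exceptional
divisors, for small $s>0$. We use the fact that, as $s\to0$, $\omega_s$
converges to the flat form smoothly on compact sets disjoint from these
divisors \cite{RuZh}.

\begin{prop}
\label{p:ex}
The flat torus $T$ contains an admissible SL $3$-fold, and so does
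$(Z,\omega_s)$ for all small $s$.
\end{prop}

\begin{proof}
For $j\in\Z_3$ let $T_j$ be a translate of the SL torus
$\gamma^j(\R^3/\Z^3)$. Each pair meets transversely in one point, and we
choose the translations so that the three points are distinct. By symmetry,
whether $T_j$ is the positive branch at $T_j\cap T_{j+1}$ does not depend
on $j$. So equal weights give total charge zero on each $T_j$. Theorem
\ref{t:glue} yields an embedded SL 3-fold
\[
X\cong T^3\,\#\,T^3\,\#\,T^3\,\#\,(S^1\times S^2).
\]
A closed orientable surface bundle over the circle is aspherical or is
$S^1\times S^2$, so $X$ does not fibre. Any embedded SL 3-fold in a flat
torus is free, because the translations $v\in\C^3$ give harmonic forms
$(v\cdot\omega)|_X$ that span each cotangent space. Hence $X$ is admissible
in $T$.

We claim that for almost every $v\in T$, the image of $X+v$ in $T/\Z_3$
avoids the singular points and is nodal and free. The first assertion is
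clear. Double points correspond to pairs $(x,x')\in X\times X$ with
\[
\Xi(x,x'):=\gamma x'-x=(1-\gamma)v ,
\]
and they are transverse when $(1-\gamma)v$ is a regular value of $\Xi$. At
such a point the translation forms span $T_x^*X\oplus T_{x'}^*X$ unless
$T_xX\cap T_{x'}X\ne0$ in $\C^3$. A third sheet passes through the point
only if $-\gamma^2x-\gamma x'\in X$.

Now $X$ is connected and real analytic, and contains pieces $C^1$-close to
$T_0$ and to $T_1$. So the first exceptional condition defines a proper
analytic subset of $X\times X$. The analytic map
$(x,x')\mapsto-\gamma^2x-\gamma x'$ is a submersion at pairs of points near
$T_0$, and hence almost everywhere. So the second condition also defines a
set of measure zero. The images of both sets under $\Xi$ have measure zero
in $T$, and Sard's theorem proves the claim.

Regard this image as an immersed 3-fold in $Z$. It is disjoint from the
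exceptional divisors, so $\omega_s$ is exact on it, and the holomorphic
volume form is unchanged. By Theorem \ref{t:mclean}(ii) it deforms to an
admissible SL 3-fold for $\omega_s$ when $s$ is small.
\end{proof}

\begin{cor}
There is a compact Ricci-flat Calabi--Yau $3$-fold with holonomy $\SU(3)$,
and a constant $c>0$, such that it contains connected embedded SL $3$-folds
$L$ of arbitrarily large volume with $b^1(L)\geq\exp\exp(c\vol(L))$.
Arbitrarily $C^\infty$-close to its Ricci-flat metric there are K\"ahler
metrics for which one homology class contains infinitely many
diffeomorphism types of connected embedded SL $3$-folds.
\end{cor}

\begin{proof}
Combine Proposition \ref{p:ex} with Theorems \ref{t:A} and \ref{t:B}.
\end{proof}

The metrics constructed in \S\ref{s6} are smooth but not real analytic, so
the proof of Theorem \ref{t:B} cannot be carried over to Ricci-flat ones.
It remains an open question whether, for a Ricci-flat metric, each homology
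class contains only finitely many topological types of SL 3-fold.

\end{document}
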